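\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E_p}
\newcommand{\cM}{\mathcal M_p}
\newcommand{\cT}{\mathcal T_p}
\newcommand{\cI}{\mathcal I_p}
\newcommand{\cP}{\mathcal P}
\newcommand{\FZ}{\mathcal F^p_{\mathbb Z}(B^3)}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}

\title{The boundary values of singular $L^p$-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

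\begin{document}

\begin{abstract}
Petrache used a slice distance to define a trace for weak $U(1)$-bundles on $B^3$, and solved the Plateau problem for boundary curvatures in $L^p$. We determine all the boundary data for which this problem is solvable. We do so on the ball of any dimension $n\geq3$, for every compact connected structure group and every $1<p<\infty$, and we compute the least energy up to a constant factor. In the original setting it is comparable to a Gagliardo-type integral of the fluxes modulo $1$ through boundary triangles. In general the fluxes are replaced by holonomies, and negative Sobolev norms of the characteristic forms must be added. For finitely many exponents the formula also contains a torsion term.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In supercritical dimensions, connections with bounded curvature energy can develop topological singularities, and the Plateau problem has to be posed in a class of weak bundles. Such classes were introduced by Kessel and Rivi\`ere \cite{KR}, and their closure properties were established by Petrache and Rivi\`ere \cite{PR1,PR2}. Since the curvature of a weak bundle is only $L^p$, even the meaning of a boundary condition is not obvious. A definition was given by Petrache \cite{P1}. Here we determine which boundary conditions can be met, and at what cost.

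\subsection{The Plateau problem for $U(1)$-bundles}

Let $1<p<3/2$, and let $\FZ$ be the class of real $L^p$ $2$-forms with integer flux through generic spheres. For $L^p$ $2$-forms $\phi_1,\phi_2$ on $S^2$ with integer integrals, the slice distance $d(\phi_1,\phi_2)$ is the infimum of $\|\alpha\|_{L^p}$ over the decompositions
\[
\phi_1-\phi_2=d\alpha+\partial I+\textstyle\sum_i n_i\delta_{a_i}.
\]
Here $I$ is an integer rectifiable $1$-current of finite mass, and the sum is finite with $n_i\in\mathbb Z$. Write $\Phi_r$ for the pullback of $\Phi\in\FZ$ by $S^2\ni x\mapsto rx$. One says that $\Phi$ has trace $\phi$ if $d(\Phi_r,\phi)\to0$ as $r\to1$.

\begin{theorem}[\cite{P1}]\label{old}
For every $L^p$ $2$-form $\phi$ on $S^2$ with integer integral, $\int|\Phi|^p$ has a minimizer among the $\Phi\in\FZ$ with trace $\phi$.
\end{theorem}

Interior regularity of the minimizers was proved in \cite{P2}, and the class was studied further in \cite{C,CG}. The same kind of trace is used in \cite{PR2} for the nonabelian problem with $n=5$, $p=2$ and $W^{1,2}$ boundary connections. These boundary data are more regular than the trace of a general competitor. A complete theory needs two more ingredients:
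\begin{itemize}
\item \emph{a description of the set of all traces;}
\item \emph{an estimate of the least energy from above and below by a quantity computed from the boundary datum.}
\end{itemize}

\subsection{Weak connections and boundary data}

Throughout, $n\geq3$, $1<p<\infty$, $B\subset\mathbb R^n$ is the unit ball, $S=\partial B$ carries its normalized measure, and $G\subset U(N)$ is a nontrivial compact connected group with Lie algebra $\mathfrak g$. Matrices carry the Hilbert--Schmidt norm. We put
\[
\ell(z)=1-|z|,\qquad m=\min\{n,\lfloor 2p\rfloor\}.
\]
The constants in $\lesssim$ and $\approx$ depend only on $n,p,G$.

The holonomy $h_A(\gamma)$ of a $\mathfrak g$-valued $1$-form $A$ along a curve is the final value of the solution of $\dot h=hA(\dot\gamma)$, $h(0)=1$. Given a Lipschitz square $\sigma:[0,1]^2\to B$, let $P(s,t)$ and $Q(s,t)$ be the holonomies along the images of the paths $(0,0)\to(s,0)\to(s,t)$ and $(s,t)\to(s,1)\to(1,1)$. A smooth connection with curvature $F$ satisfies the nonabelian Stokes formula
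\begin{equation}\label{stokes}
P(1,1)-Q(0,0)=\int_0^1\!\!\int_0^1P\,F(\partial_s\sigma,\partial_t\sigma)\,Q\,ds\,dt.
\end{equation}
A \emph{test family} is a random curve or square $\sigma$, uniformly Lipschitz and with values in a fixed compact subset of $B$, such that the law of $\sigma(z)$ has a density bounded uniformly in $z$.

\begin{definition}
A \textbf{weak connection} is a pair of $\mathfrak g$-valued forms $A\in L^1_{loc}(B)$, $F\in L^p(B)$, of degrees $1$ and $2$, which satisfies \eqref{stokes} almost surely for every test family of squares.
\end{definition}

For $G=U(1)$, $n=3$, $p<3/2$, the curvatures of weak connections form the class $2\pi i\FZ$ (Section \ref{abelian}). For $p\geq2$, weak connections are up to gauge the forms $A\in L^p$ with $F=dA+A\wedge A\in L^p$ (Remark \ref{structure}).

\begin{definition}
A \textbf{boundary datum} is a measurable map $g:S\times S\to G$ such that, almost everywhere, $g(y,x)=g(x,y)^{-1}$ and $g(x,y)=g(x,z)g(z,y)$, where $z$ is the midpoint of the shortest arc $\overline{xy}$. It is equivalent to $g^u(x,y)=u(x)^{-1}g(x,y)u(y)$ for each measurable $u:S\to G$. We set
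\[
\omega_g(x,y,z)=|g(x,y)g(y,z)g(z,x)-1|,\qquad
\cE(g)=\iiint_{S\times S\times S}\frac{\omega_g^p}{D^{2n+2p-3}},
\]
where $D$ is the diameter of $\{x,y,z\}$.
\end{definition}

The model is the holonomy $g_a(x,y)$ along $\overline{xy}$ of a connection $a$ on a bundle over $S$, written in a Borel frame. In Section \ref{sectrace} we attach to every weak connection a trace, which is a class of boundary data. The Plateau problem is
\begin{equation}\label{plateau}
\cM(g)=\inf\Big\{\int_B|F|^p:\ (A,F)\text{ is a weak connection with trace }g\Big\}.
\end{equation}

\subsection{The main theorem: a parallel with Sobolev maps}

Fix a minimal system of homogeneous generators of the algebra of real invariant polynomials on $\mathfrak g$. Let $\cP$ be the set of generators $c$ whose degree satisfies $2d_c<m$. For a current $\phi$ on $S$ and $1<q<\infty$ put
\[
\|\phi\|_{(q)}=\sup\big\{\langle\phi,\psi|_S\rangle:\ \psi\text{ a smooth form on }\bar B,\ \|d\psi\|_{L^{q'}(B)}\leq1\big\}.
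\]
This is infinite unless $\phi$ is exact, and on exact currents it is an equivalent norm of $W^{-1/q,q}(S)$. In Section \ref{secinv} we define, for every $g$ with $\cE(g)<\infty$:
\begin{itemize}
\item its \emph{characteristic forms} $c(g)$, $c\in\cP$, which are currents on $S$ and equal $c(F_a)$ when $g=g_a$ with $a$ smooth;
\item the property of being \emph{unobstructed}, which says that $g$ induces the trivial bundle on generic $(m-1)$-dimensional polyhedra in $S$;
\item a number $\cT(g)$, which is a weighted count of the $(m-1)$-simplices over which $g$ carries a nonzero charge in $\pi_{m-2}(G)$.
\end{itemize}

\begin{theorem}\label{main}
A boundary datum $g$ is the trace of a weak connection if and only if $\cE(g)<\infty$, $g$ is unobstructed, and
\[
\cI(g):=\cE(g)+\sum_{c\in\cP}\|c(g)\|_{(p/d_c)}^{p/d_c}+\cT(g)<\infty .
\]
In this case the infimum \eqref{plateau} is attained and $\cM(g)\approx\cI(g)$. The term $\cT(g)$ can be omitted unless $2p=m$ and $\pi_{m-2}(G)$ has torsion.
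\end{theorem}

\begin{proof}
Propositions \ref{traceineq} and \ref{necessity} give the necessity of the conditions and $\cI\lesssim\cM$. Proposition \ref{sufficiency} gives their sufficiency and $\cM\lesssim\cI$. The minimizer is provided by Proposition \ref{existence}, and the last statement is Lemma \ref{omit}.
\end{proof}

The following three special cases are proved in Section \ref{seccases}. The first one contains Theorem \ref{old}.

\begin{corollary}\label{corU1}
Let $G=U(1)$, $n=3$ and $1<p<3/2$. The traces of $2\pi i\FZ$ are exactly the data with $\cE(g)<\infty$. Every finite measure $\phi$ on $S^2$ with $\phi(S^2)\in\mathbb Z$ defines such a datum $g_\phi$, and
\[
\cM(g_\phi)\approx\iiint\frac{\dist\big(\phi(\Delta_{xyz}),\mathbb Z\big)^p}{D^{2p+3}}\lesssim\big(|\phi|(S^2)\big)^{p-\frac12},
\]
where $\Delta_{xyz}$ is the spherical triangle with vertices $x,y,z$. If $\phi\in L^p$, then \eqref{plateau} for $g_\phi$ is the problem of Theorem \ref{old}, with $F=2\pi i\Phi$.
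\end{corollary}

\begin{corollary}\label{corpure}
The estimate $\cM(g)\approx\cE(g)$ holds for all boundary data if and only if $m=2$, or $m=3$ and $G$ is simply connected, or $m=4$ and $G$ is semisimple.
\end{corollary}

\begin{corollary}\label{corsmooth}
Let $a$ be a smooth connection on a bundle over $S$. Then $g_a$ is a trace if and only if $2p<n$ or the bundle is trivial. In that case, if $2p\neq m$ or $\pi_{m-2}(G)$ is torsion-free,
\[
\cM(g_a)\approx\cE(g_a)+\sum_{c\in\cP}\|c(F_a)\|^{p/d_c}_{W^{-d_c/p,\,p/d_c}(S)}.
\]
\end{corollary}

For $SU(2)$ and $n\geq5$, for example, the holonomy integral alone gives the least energy when $p<5/2$, which includes the Yang--Mills case. For $p\geq5/2$ one has to add the $W^{-2/p,p/2}$-energy of $\operatorname{tr}(F_a\wedge F_a)$.

These results parallel the trace theory of Sobolev maps, with the classifying space $BG$ as target and $2p$ as exponent. For maps, the basic extension theorem is due to Hardt and Lin \cite{HL}, and obstructions were found in \cite{HL,BD,B}. Van Schaftingen \cite{VS} determined when the trace is onto. His condition requires the lower homotopy groups of the target to be finite, and the way we choose skeleta avoiding a bad set comes from that circle of ideas. For $BG$ infinite groups cannot be excluded. We can treat them because $BG$ is rationally a product of Eilenberg--MacLane spaces, so that the quantitative topology of Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} applies. Traces of sections with respect to a \emph{fixed} connection are studied in \cite{VSW}.

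We also borrow the random radial gauges of \cite{TT}, the interpolation of lattice gauge fields of \cite{L,PS}, the universal connection of \cite{NR}, and the definition of a Jacobian through an extension from \cite{BBM}.

\subsection{Outline of the paper}

Section \ref{secclosure} contains the closure theorem. In Section \ref{sectrace} we define the trace by a slice distance and obtain minimizers. The invariants of a boundary datum are defined in Section \ref{secinv}. The two halves of the main estimate are proved in Sections \ref{seclower} and \ref{secupper}. Section \ref{seccases} treats the special cases, and Section \ref{secq} lists some questions.

\section{Gauges and the closure theorem}\label{secclosure}

Since $G$ is unitary, $|h_A(\gamma)-h_{A'}(\gamma)|\leq\int_\gamma|A-A'|$. Moreover \eqref{stokes} gives
\begin{equation}\label{flux}
|h_A(\partial\sigma)-1|\leq\int_\sigma|F|\quad\text{almost surely},
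\end{equation}
where area is counted with multiplicity. We use this also for countable unions of test families. For a test family, $\E|\phi(\sigma(z))|$ is controlled by the $L^1$-norm of $\phi$ on a compact set. This has three consequences.
\begin{enumerate}
\item Formula \eqref{stokes} passes to strong $L^1_{loc}$-limits of $(A,F)$, because $P,Q$ are bounded and converge in measure.
\item It suffices to check \eqref{stokes} for almost every translate of each Lipschitz square. Indeed, for a test family $\sigma$, Fubini's theorem then gives it for $\sigma+a$ for almost every small $a$, and (1) allows us to let $a\to0$.
\item Let $u\in W^{1,1}_{loc}(B,G)$ and $A^u=u^{-1}Au+u^{-1}du$. By mollification, $u$ is almost surely absolutely continuous along a test family of curves. Hence $h_{A^u}(\gamma)=u(\gamma(0))^{-1}h_A(\gamma)u(\gamma(1))$ almost surely, and $(A^u,u^{-1}Fu)$ is a weak connection if $(A,F)$ is.
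\end{enumerate}

\subsection{Radial gauges}

Let $\Sigma\subset B$ be a locally finite union of simplices of dimension at most $n-3$. Let $f$ be a locally Lipschitz map from $B\setminus\Sigma$ to a manifold carrying a smooth $G$-bundle with a smooth connection. If the pulled back curvature $F$ is in $L^p(B)$, we call the pullback a \emph{singular bundle}.

\begin{lemma}\label{gauge}
Every weak connection, and every singular bundle, is in a suitable gauge a weak connection with $\|A\|_{L^p(B)}\lesssim\|F\|_{L^p(B)}$.
\end{lemma}

\begin{proof}
Put $H_b(z)=2\int_0^1|F|((1-t)b+tz)\,dt$. One of $t$ and $1-t$ is at least $1/2$, so $\iint H_b(z)^p\,dz\,db\lesssim\int|F|^p$. Let $u(x)=h([x,b])$. Apply \eqref{flux} to the triangles with vertices $b,x,y$. We can choose $b$ so that $\|H_b\|_{L^p}\lesssim\|F\|_{L^p}$ and
\[
|u(x)^{-1}h([x,y])u(y)-1|\leq\int_{[x,y]}H_b\quad\text{for a.e. }(x,y).
\]
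In particular $|u(x)-u(y)|\leq\int_{[x,y]}(H_b+|A|)$. The difference quotients of $u$ are thus locally equi-integrable, and $u\in W^{1,1}_{loc}$. Differentiating the displayed inequality gives $|A^u|\lesssim H_b$.

For a singular bundle, almost every triangle and almost every translate of a Lipschitz square misses $\Sigma$. There \eqref{stokes} holds, being the smooth formula along $f\circ\sigma$. The argument above, carried out in local trivializations, shows that the frame obtained by transport from $b$ is $W^{1,1}_{loc}$ off $\Sigma$, and that in this frame $|A|\lesssim H_b$. By (2) and (3), the result is a weak connection.
\end{proof}

\begin{rmk}\label{structure}
If $A\in L^2_{loc}$, then \eqref{stokes} is equivalent to $F=dA+A\wedge A$ in distributions. One direction follows by mollifying $A$ and using (1). For the other, write the holonomy of $[x,x+\epsilon e_i]$ as $1+\epsilon a_i(x)$, so that $a_i\to A_i$ in $L^2_{loc}$. Then divide \eqref{stokes} for the coordinate squares of side $\epsilon$ by $\epsilon^2$, and let $\epsilon\to0$.
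\end{rmk}

\subsection{Weak closure}

For the related weak continuity of $dA+A\wedge A$, see \cite{ChG}.

\begin{proposition}\label{closure}
Let $(A_j,F_j)$ be weak connections converging weakly in $L^p(B)$ to $(A,F)$. Then $(A,F)$ is a weak connection, and $\E|h_{A_j}(\gamma)-h_A(\gamma)|\to0$ for each test family of curves.
\end{proposition}

\begin{proof}
Write $h_j=h_{A_j}$. Applying \eqref{flux} to the squares $\gamma(s)+tv$, and bounding the two short sides by $\int|A_j|$, we get for small $v$
\begin{equation}\label{transl}
\E|h_j(\gamma+v)-h_j(\gamma)|\leq C|v|,
\end{equation}
with $C$ independent of $j$.

Fix a single curve $\gamma$ and let $a$ range in a small ball $O$. The functions $k_j(t,a)=h_j(\gamma|_{[0,t]}+a)$ are uniformly Lipschitz in $t$ with values in $L^1(O)$. By \eqref{transl} they are precompact in $L^1(O)$ for each $t$. Being bounded, they are precompact in $C([0,1],L^{p'}(O))$. We may therefore pass to the limit in
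\[
k_j(t,a)=1+\int_0^tk_j(s,a)A_j(\gamma(s)+a)(\dot\gamma(s))\,ds .
\]
Uniqueness for this equation shows that the only limit point is $h_A(\gamma|_{[0,t]}+a)$.

It follows that for the translates of a fixed square, $P_j$ and $Q_j$ converge strongly in every $L^q([0,1]^2\times O)$, $q<\infty$, while the curvature term converges weakly in $L^p$. So \eqref{stokes} passes to the limit, and (2) applies. Now \eqref{transl} holds also for $A$. Averaging it over small $v$ reduces the last claim to the case of translates.
\end{proof}

\section{Definition of the boundary value}\label{sectrace}

\subsection{A slice distance}

For boundary data put
\[
d_G(g,g')=\inf_u\|g^u-g'\|_{L^1(S\times S)}.
\]
This is a distance on equivalence classes. Indeed, suppose $g^{u_j}\to g'$ almost everywhere. Fix a generic $x$ and a subsequence along which $u_j(x)$ converges. Then $u_j(y)=g(x,y)^{-1}u_j(x)g^{u_j}(x,y)$ converges almost everywhere to some $u$, and $g'=g^u$.

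\subsection{Regularity on slices}

Let $(A,F)$ be a weak connection. Its slices $h_A(r\,\overline{xy})$ are boundary data for almost every $r$. We replace them by the equivalent data
\[
g_r(x,y)=u_r(x)\,h_A(r\,\overline{xy})\,u_r(y)^{-1},\qquad u_r(x)=h_A([x/2,rx]).
\]
Apply \eqref{flux} to annular sectors and to spherical triangles, with random vertices and radii. By rotation invariance these are countable unions of test families. We obtain, almost everywhere,
\begin{equation}\label{slices}
|g_r(x,y)-g_{r'}(x,y)|\leq\int_{r'}^r\rho\int_{\overline{xy}}|F(\rho\,\cdot)|\,d\rho,\qquad
\omega_{g_r}(x,y,z)\leq r^2\int_{\Delta_{xyz}}|F(r\,\cdot)|.
\end{equation}
After a change on a null set, $r\mapsto g_r(x,y)$ is continuous on $(0,1]$ for almost every $(x,y)$, and the first inequality holds for all $r'<r\leq1$. By H\"older's inequality,
\begin{equation}\label{holder}
d_G(g_r,g_{r'})\lesssim|r-r'|^{1-1/p}\|F\|_{L^p},\qquad \tfrac12\leq r',r\leq1 .
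\end{equation}

\begin{definition}
The \textbf{trace} of $(A,F)$ is the class of $g_1$, that is, the $d_G$-limit of its slices.
\end{definition}

The trace is gauge invariant. For an interval $J\subset(0,1]$ and a function $\phi\geq0$ put
\[
I_J[\phi](x,y,z)=\int_J\Big(\frac{\rho^2}{|J|}\int_{\Delta_{xyz}}\phi(\rho\,\cdot)+\rho\int_{\partial\Delta_{xyz}}\phi(\rho\,\cdot)\Big)d\rho .
\]
Move the three edges of a triangle to a common radius in $J$ and average over that radius. By \eqref{slices}, for almost every triple and all $r_1,r_2,r_3\in J$,
\begin{equation}\label{plaq}
|g_{r_1}(x,y)g_{r_2}(y,z)g_{r_3}(z,x)-1|\leq I_J[|F|](x,y,z).
\end{equation}
From now on $R$ denotes a uniformly random element of $SO(n)$. A spherical triangle has area $\lesssim D^2$ and perimeter $\lesssim D$. So Minkowski's inequality gives, for $q\geq1$ and $r=\sup J$,
\begin{equation}\label{mink}
\|I_J[\phi](Rx,Ry,Rz)\|_{L^q(dR)}\lesssim\Big(\frac{r^2D^2}{|J|}+rD\Big)\int_J\|\phi(\rho\,\cdot)\|_{L^q(S)}\,d\rho .
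\end{equation}

\begin{proposition}\label{traceineq}
If $(A,F)$ has trace $g$, then $\cE(g)\lesssim\int_B|F|^p$.
\end{proposition}

\begin{proof}
For dyadic $t\leq2$, the set $\{t/2<D\leq t\}$ is rotation invariant and has measure $\lesssim t^{2(n-1)}$. On it we use \eqref{plaq} and \eqref{mink} with $J=[1-t/4,1]$. This gives
\[
\cE(g)\lesssim\sum_tt\Big(\frac1t\int_{1-t/4}^1\|F(\rho\,\cdot)\|_{L^p(S)}\,d\rho\Big)^p,
\]
and Hardy's inequality concludes the proof.
\end{proof}

\begin{proposition}\label{existence}
If $\cM(g)<\infty$, then the infimum \eqref{plateau} is attained.
\end{proposition}

\begin{proof}
By Lemma \ref{gauge} and Proposition \ref{closure}, some minimizing sequence converges weakly in $L^p$ to a weak connection $(A,F)$, and the slices converge in $L^1(dr\,dx\,dy)$. By \eqref{holder}, the distance between $g$ and the trace of $(A,F)$ is at most $C(1-r)^{1-1/p}$ for almost every $r>1/2$, so it is zero. Finally the energy is weakly lower semicontinuous.
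\end{proof}

\section{The invariants of a boundary datum}\label{secinv}

We sample $g$ at random points on all scales and interpolate the resulting lattice gauge field. This produces a classical bundle outside a bad set, and the invariants are read off from it. The auxiliary choices below are made once and for all, and Theorem \ref{main} holds for any of them.

\subsection{Interpolation of lattice fields}

Let $W=\{(z,t):z\in B,\ 0<t\leq\ell(z)\}$, and identify $B$ with the \emph{top} $\{t=\ell(z)\}$. The rest of $W$ is used only in Section \ref{seclower}. Fix a Whitney partition of unity $(\lambda_v)$ on $W$ with the following properties. It is indexed by points $v=(z_v,t_v)\in W$, each at distance $\gtrsim t_v$ from the others. The function $\lambda_v$ is supported in the ball of radius $t_v/2$ about $v$ and satisfies $|d\lambda_v|\lesssim1/t_v$. It vanishes on the top unless $v$ lies on the top. Put $B_v=\bar B(z_v,t_v/2)\subset B$. The partition defines a map $\lambda$ from $W$ to the nerve of the cover by the sets $\{\lambda_v>0\}$. Order the vertices of the nerve, and colour them with $M\geq n$ colours so that adjacent vertices have different colours.

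Let $V$ be the Stiefel manifold of linear isometries $\iota:\mathbb C^N\to(\mathbb C^N)^M$, and let $X=V/G$. The orthogonal projection of $\iota^*d\iota$ to $\mathfrak g$ is a connection on $V\to X$, whose curvature we call $\Theta$. We write $f^*c$ for the pullback of the closed form $c(\Theta)$ by a Lipschitz map $f$.

Since $V$ is $(n+1)$-connected, the compact manifold $X$ has the homotopy type of $BG$ through dimension $n+1$. In particular it is simply connected, and $\pi_j(X)\cong\pi_{j-1}(G)$ for $j\leq n$. By the theorems of Borel and Cartan, $H^*(BG,\mathbb R)$ is the free algebra on the Chern--Weil classes of our generators. Hence $BG$ is rationally a product of spaces $K(\mathbb Q,2d_c)$, and for $j\leq n$:
\begin{itemize}
\item if $j$ is odd, then $\pi_j(X)$ is finite;
\item if $j=2d$, then the periods of the forms $c(\Theta)$ with $d_c=d$ define a homomorphism $\per$, with finite kernel, from $\pi_j(X)$ onto a full lattice.
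\end{itemize}

A \emph{lattice field} on a subcomplex of the nerve assigns elements $U_{vw}=U_{wv}^{-1}\in G$ to its edges. For a simplex $\sigma$ let $\kappa_\sigma$ be the maximum of $|U_{uv}U_{vw}U_{wu}-1|$ over its triangles. Let $\kappa_v$ be the maximum of $\kappa_\sigma$ over the simplices of the subcomplex containing $v$.

\begin{lemma}\label{interp}
There is $\epsilon_0>0$ such that, on each simplex $\sigma$ with $\kappa_\sigma\leq\epsilon_0$, there are maps $T_{vw}:\sigma\to G$, indexed by pairs of vertices of $\sigma$, with
\[
T_{uv}T_{vw}=T_{uw},\qquad |T_{vw}-U_{vw}|+\operatorname{Lip}(T_{vw})\lesssim\kappa_\sigma .
\]
They are compatible with restriction to faces containing $v$ and $w$. They depend only on $U|_\sigma$, and do so in a Borel way.
\end{lemma}

\begin{proof}
On edges put $T_{vw}=U_{vw}$. A $G$-valued map with small Lipschitz constant on a subset of a simplex extends to the simplex with a comparable constant: use McShane's formula and the nearest point projection to $G$.

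Let $\sigma=[0,\dots,j]$ with $j\geq2$, and let $\tau_i$ be the face opposite to $i$. By induction $T_{vw}$ is defined on the $\tau_i$ with $i\neq v,w$. We construct $a_0=1,a_1,\dots,a_j:\sigma\to G$ with $a_w=a_vT_{vw}$ on those faces, and then set $T_{vw}=a_v^{-1}a_w$.

Prescribe $a_1=T_{01}$ on $\tau_2\cup\dots\cup\tau_j$, and $a_1=T_{02}T_{21}$ on $\tau_0\cap\tau_1$. For $i\geq3$ the two prescriptions agree on $\tau_0\cap\tau_1\cap\tau_i$, by the cocycle identity on $\tau_i$. On $\tau_0\cap\tau_1\cap\tau_2$ both equal $T_{03}T_{31}$. Extend $a_1$ to $\sigma$.

For $w=2,\dots,j$ in turn, and each $i\neq w$, prescribe $a_w=a_vT_{vw}$ on $\tau_i$, where $v<w$ and $v\neq i$. This does not depend on $v$. On $\tau_i\cap\tau_{i'}$ one can use the same $v$ for both faces, except when $w=2$ and $\{i,i'\}=\{0,1\}$. In that case the prescriptions agree by the choice of $a_1$. Extend $a_w$ to $\sigma$.

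All the prescribed maps have Lipschitz constant $\lesssim\kappa_\sigma$. Indeed this holds on each face, and their domains are connected polyhedra, with the exception of $a_1$ for $j=2$. That map takes just the two values $U_{01}$ and $U_{02}U_{21}$.
\end{proof}

Call $v$ \emph{bad} if $\kappa_v>\epsilon_0$ and \emph{good} otherwise, and put $\chi=\sum_{v\text{ good}}\lambda_v$. Let $J_w$ be the inclusion of $\mathbb C^N$ as the block given by the colour of $w$, and let $\mu_w=\lambda_w/(\sum\lambda_u^2)^{1/2}$. For good $v$ define on $\{\lambda_v>0\}$
\[
e_v=\sum_w\mu_w\,J_w\,(T_{wv}\circ\lambda)\in V .
\]
Since $e_w=e_vT_{vw}$, these frames project to a single locally Lipschitz map $f:\{\chi>0\}\to X$, the \emph{interpolation} of $U$. The connection form in the frame $e_v$ is $A_v=\sum\mu_w^2T_{wv}^{-1}dT_{wv}$. Each term of $de_v^*\wedge de_v$ contains a factor $dT_{wv}$ or its adjoint, because the blocks are orthogonal and $d\mu_w\wedge d\mu_w=0$. So on $\{\lambda_v>0\}$
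\begin{equation}\label{fbounds}
|df|\lesssim t_v^{-1},\qquad|A_v|\lesssim\kappa_vt_v^{-1},\qquad|f^*\Theta|\lesssim\kappa_vt_v^{-2}.
\end{equation}
The same bounds hold for the restriction of $f$ to any Lipschitz curve or surface.

\subsection{The regularization of a datum}

Let $\cE(g)<\infty$. Choose a Borel representative with $g(x,x)=1$ and $g(y,x)=g(x,y)^{-1}$ everywhere. For the top vertices, choose independent points $\xi_v$ uniformly in $S\cap B(z_v,2t_v)$, and put $U_{vw}=g(\xi_v,\xi_w)$. Let $f_0$ be the interpolation of this field on $B$, and let $Z$ be the union of the balls $B_v$ with $v$ bad. Then $\chi=1$ outside $Z$.

For dyadic $t$ and a large constant $C$ put $e(t)=t^{-2(n-1)}\int_{\{D\leq Ct\}}\omega_g^p$. Then
\begin{equation}\label{et}
\sum_tt^{1-2p}e(t)\lesssim\cE(g).
\end{equation}
The caps at scale $t$ have measure $\approx t^{n-1}$ and bounded overlap. Thus $\E\sum_{t_v\approx t}\kappa_v^p\lesssim t^{1-n}e(t)$, and
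\begin{equation}\label{latticeenergy}
\E\sum_{v\text{ bad}}t_v^{n-2p}\lesssim\E\sum_v\kappa_v^p\,t_v^{n-2p}\lesssim\cE(g).
\end{equation}

Fix a Whitney triangulation $K$ of $B$, obtained by subdividing Whitney cubes, whose $(n-1)$-skeleton avoids the origin. Its simplices have finitely many shapes, and those of positive dimension have diameter $\approx\ell(\sigma):=\dist(\sigma,S)$. For a family $\mathcal S$ of simplices of a rotated copy of $K$ put
\[
\|\mathcal S\|=\sum_{\sigma\in\mathcal S}\ell(\sigma)^{n-2p}.
\]

\begin{lemma}\label{righttrace}
For almost every sample $(\xi_v)$ the following holds. Let $\mathcal S$ be a family of $n$-simplices covering $Z$, with $\|\mathcal S\|<\infty$. If $f$ defines a singular bundle and $f=f_0$ outside $\bigcup\mathcal S$, then this bundle has trace $g$.
\end{lemma}

\begin{proof}
Let $t$ be dyadic. Cut the arc between two uniformly random points of $S$ into $1/t$ equal pieces. The endpoints $(x,y)$ of each piece have the same rotation invariant law $\nu_t$. It is supported in $\{|x-y|\leq\pi t\}$ and has density at most $t^{1-n}$, since $|\sin(\vartheta/t)|\leq t^{-1}\sin\vartheta$. By the midpoint identity, any two boundary data satisfy
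\begin{equation}\label{pieces}
\|g'-g\|_{L^1}\leq t^{-1}\int|g'-g|\,d\nu_t .
\end{equation}

Let $v(z)$ be a vertex maximizing $\lambda_v(z)$. Outside $\bigcup\mathcal S$ use the frame $e_{v(z)}(z)\,g(\xi_{v(z)},z/|z|)$, and elsewhere any Borel frame. Let $g'$ be the slice in this frame at a generic radius $r$ with $C_1t<1-r<2C_1t$. For $C_1$ large, the short arc $r\,\overline{xy}$ lies in $\{\lambda_v>0\}$, where $v=v(rx)$. Put $w=v(ry)$. If the arc misses $\bigcup\mathcal S$, then \eqref{fbounds} gives $g'(x,y)=g(x,\xi_v)U_{vw}g(\xi_w,y)+O(\kappa_v)$. Therefore
\[
|g'(x,y)-g(x,y)|\lesssim\kappa_v+\omega_g(x,\xi_v,\xi_w)+\omega_g(x,\xi_w,y).
\]
Sum the right side over the boundedly many $v,w$ at scale $t$ near $x$, and let $Y_t$ be its $\nu_t$-integral. The nondegenerate triples which occur have density $\lesssim t^{-2(n-1)}$ on $\{D\leq Ct\}$. So $\E Y_t\lesssim e(t)^{1/p}\lesssim t^{2-1/p}\cE(g)^{1/p}$. As $p>1$, we get $\E\sum_tY_t/t<\infty$, and $Y_t=o(t)$ almost surely.

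The arc meets $\bigcup\mathcal S$ with $\nu_t$-probability $\lesssim t^{2p-1}\|\mathcal S\|=o(t)$. Now \eqref{pieces} shows that the slices converge to $g$.
\end{proof}

\subsection{Characteristic forms}

A form $\eta\in L^1(B)$ with $d\eta\in L^1(B)$ has a trace on $S$, the current $\psi\mapsto\int_Bd(\eta\wedge\psi)$. A cutoff argument shows that it vanishes if $\int|\eta|/\ell<\infty$.

Let $c\in\cP$, $k=2d_c$ and $q=p/d_c$. Then $q>1$ and $k+1\leq2p$. We have $d(\chi f_0^*c)=d\chi\wedge f_0^*c$ in $B$, as one sees by replacing $\chi$ with $(\chi-\epsilon)_+$. By \eqref{fbounds},
\begin{equation}\label{chernbounds}
\int_B|\chi f_0^*c|^q\lesssim\sum_v\kappa_v^p\,t_v^{n-2p},\qquad
\int_B|d(\chi f_0^*c)|\lesssim\sum_{v\text{ bad}}t_v^{n-k-1}.
\end{equation}
Both are almost surely finite. Changing finitely many $\xi_v$ changes $\chi f_0^*c$ only on a compact subset of $B$. By Kolmogorov's zero-one law, its trace is almost surely independent of the sample.

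\begin{definition}
The \textbf{characteristic form} $c(g)$ is the trace of $\chi f_0^*c$.
\end{definition}

\subsection{Obstructions and charges}

Let $Y$ be a finite complex of dimension at most $m-1$, and let $\gamma:Y\to S$ be Lipschitz. Take $R$ independent of the sample. The set $R\gamma(Y)$ meets a given cap of radius $t$ with probability at most $C_\gamma t^{n-m}$. Since $m\leq2p$, \eqref{latticeenergy} and the Borel--Cantelli lemma show that almost surely $rR\gamma(Y)$ misses $Z$ for all $r$ close to $1$.

\begin{definition}
The datum $g$ is \textbf{unobstructed} if for each such $\gamma$, almost surely, $f_0\circ(rR\gamma)$ is null-homotopic for $r$ close to $1$.
\end{definition}

The \emph{shadow} $\sh(E)$ of $E\subset B\setminus\{0\}$ is the union of the segments $[x,x/|x|)$ with $x\in E$. Put $\pi_r(x)=rx/|x|$. If $\sigma$ is an $(m-1)$-simplex of $RK$ and $r$ is close to $1$, then the radial homotopy from $\sigma$ to $\pi_r\sigma$ is a map on $\sigma\times[0,1]$. We call its restriction to the boundary the \emph{sphere of $\sigma$}.

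\begin{definition}
The simplex $\sigma$ is \textbf{charged} if $\sigma\cup\sh(\partial\sigma)$ misses $Z$ and $f_0$ is not null-homotopic on the sphere of $\sigma$ for $r$ close to $1$. We set
\[
\cT(g)=\E\,\big\|\{\text{charged $(m-1)$-simplices of }RK\}\big\| .
\]
\end{definition}

\begin{lemma}\label{shadow}
Let $v$ be any vertex. Let $\mathcal S$ be the family of $j$-simplices of $RK$ whose shadow meets $B_v$, where $j\leq n-1$ and $j+1<2p$. Then $\E\|\mathcal S\|\lesssim t_v^{n-2p}$. The same bound holds for the family of $(m-1)$-simplices which themselves meet $B_v$.
\end{lemma}

\begin{proof}
Only simplices of dyadic size $s\gtrsim\ell(z_v)\geq t_v$ matter, and there are $\lesssim s^{1-n}$ of each size. The radial projection of one of them meets that of $B_v$ with probability $\lesssim s^jt_v^{n-1-j}$. (Only the part of $B_v$ away from the origin is relevant.) So the size $s$ contributes $\lesssim t_v^{n-1-j}s^{j+1-2p}$. For the first claim we sum over $s\gtrsim t_v$. For the second, only the sizes $s\approx\ell(z_v)$ occur, and $m\leq2p$.
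\end{proof}

\section{The lower bound}\label{seclower}

\begin{proposition}\label{necessity}
If $(A,F)$ has trace $g$, then $g$ is unobstructed and $\cI(g)\lesssim E:=\int_B|F|^p$.
\end{proposition}

\begin{proof}
We know that $\cE(g)\lesssim E$. After changing all the slices by one gauge, $g_1=g$.

\emph{Step 1: extension of $f_0$ to $W$.} For every vertex put $r_v=|z_v|+t_v\leq1$, and choose independent points $\xi_v$ uniformly in $S\cap B(z_v/r_v,2t_v/r_v)$. Set
\[
U_{vw}=g_{\min\{r_v,r_w\}}(\xi_v,\xi_w).
\]
On the top this is the previous field, so its interpolation $f$ agrees there with $f_0$. In this proof $\kappa_v$ and the word ``bad'' refer to the field on the whole nerve, and $\chi'$ denotes the corresponding cutoff. On the top, $\chi'\leq\chi$.

Consider the triangles $uvw$ of the nerve with $t_v\approx t$ and $|r_v-r|\leq t$, where $r\in t\mathbb N$ and $r\geq t$. Their radii lie in an interval $J\subset(0,1]$ of length $\approx t$, on which $\rho\approx r$. The sum of the laws of their triples $(\xi_u,\xi_v,\xi_w)$ is dominated by a rotation invariant measure of mass $\lesssim(r/t)^{n-1}$, supported in $\{D\lesssim t/r\}$. Use \eqref{mink} and H\"older's inequality, and sum over $r$. For $q\geq1$ this gives
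\begin{equation}\label{sumI}
\E\sum_{\text{triangles of scale }t}I_J[\phi]^q\lesssim t^{2q-n}\int_B\phi^q .
\end{equation}
With $q=p$ and \eqref{plaq} we obtain, for each $t$,
\begin{equation}\label{onescale}
\E\sum_{t_v\approx t}\kappa_v^p\,t^{n-2p}\lesssim E .
\end{equation}
For a small constant $\epsilon_1$ we have $I_J[\epsilon_1t^{-2}]\leq\epsilon_0/2$. So \eqref{sumI}, with $q=1$ and $\phi=|F|1_{\{|F|>\epsilon_1t^{-2}\}}$, bounds the expected number of bad vertices at scale $t$. Summing over dyadic $t$ and using $p>1$,
\begin{equation}\label{allscales}
\E\sum_{v\text{ bad}}t_v^{n-2p}\lesssim\int_B|F|\sum_{t^2|F|>\epsilon_1}t^{2-2p}\lesssim E .
\end{equation}

For $0<\epsilon\leq1$ put $f^\epsilon(z)=f(z,\min\{\ell(z),\epsilon\})$, and define $\chi^\epsilon$ from $\chi'$ in the same way. The map $f^\epsilon$ is defined outside the union $Z^\epsilon$ of the bad balls $B_v$ with $t_v\leq2\epsilon$. It equals $f_0$ where $\ell\leq\epsilon$.

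\emph{Step 2: characteristic forms.} Let $c\in\cP$, $k=2d_c$, $q=p/d_c$ and $\eta^\epsilon=\chi^\epsilon(f^\epsilon)^*c$. Near $S$ this form differs from $\chi f_0^*c$ by $(\chi-\chi')f_0^*c$, and
\[
\int_B\frac{|(\chi-\chi')f_0^*c|}{\ell}\lesssim\sum_{v\text{ bad}}t_v^{n-k-1}<\infty .
\]
So $\eta^\epsilon$ has trace $c(g)$. Moreover $\|d\eta^\epsilon\|_{L^1}$ is bounded by the part of this sum with $t_v\leq2\epsilon$, which tends to zero almost surely. Hence $\|c(g)\|_{(q)}\leq\liminf_{\epsilon\to0}\|\eta^\epsilon\|_{L^q}$. By \eqref{onescale}, \eqref{chernbounds} and \eqref{latticeenergy}, $\E\|\eta^\epsilon\|_{L^q}^q\lesssim E$. Fatou's lemma gives $\|c(g)\|_{(q)}^q\lesssim E$.

\emph{Step 3: obstructions.} Let $\gamma:Y\to S$ be Lipschitz, with $\dim Y\leq m-1$. Fix a smooth $\zeta$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,1]$. Take $b$ uniformly in a small ball about the origin, and put
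\[
\Gamma(y,r)=rR\gamma(y)+\zeta(r)b,\qquad0\leq r<1 .
\]
For fixed $y$ and uniformly random $r$, this point has a bounded density. For $r\leq1/2$ this is due to $b$. For $r\geq1/2$ the law is rotation invariant and $\partial_r|\Gamma|\geq1/2$.

If $\Gamma$ meets $B_v$ over a $j$-simplex of $Y$, then a set of parameters of measure at least $C_\gamma^{-1}t_v^{j+1}$ is mapped to the doubled ball. So $\Gamma$ meets $B_v$ with probability at most $C_\gamma t_v^{n-m}$. By \eqref{allscales}, almost surely $\Gamma$ misses $Z^\epsilon$ for small $\epsilon$. Then $f^\epsilon\circ\Gamma$ is a null-homotopy of $f_0\circ(rR\gamma)$ for $r$ close to $1$.

\emph{Step 4: charges.} Let $\sigma$ be an $(m-1)$-simplex of $RK$ such that $\sigma\cup\sh(\partial\sigma)$ misses all the bad balls. By the Borel--Cantelli lemma again, $\sh(\sigma)$ almost surely misses $Z^\epsilon$ for some $\epsilon$. Take $r>1-\epsilon$ close to $1$. On the sphere of $\sigma$, the maps $f^{\epsilon'}$ with $\epsilon\leq\epsilon'\leq1$ form a homotopy from $f^\epsilon$ to $f_0$. Since $f^\epsilon$ is defined on all of $\sh(\sigma)$, the simplex is not charged. Lemma \ref{shadow}, with $j=m-2$, and \eqref{allscales} now give $\cT(g)\lesssim E$.
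\end{proof}

\section{Construction of an extension}\label{secupper}

\subsection{Two facts from quantitative topology}

We use the following theorem of \cite{CDMW}. Let $Y$ be a finite complex, and let $X$ be a finite complex which is rationally equivalent, through the dimension of $Y$, to a product of simply connected Eilenberg--MacLane spaces. Then homotopic $\Lambda$-Lipschitz maps $Y\to X$, with $\Lambda\geq1$, are joined by a $C(Y,X)\Lambda$-Lipschitz homotopy $Y\times[0,1]\to X$. For our simply connected $X$ and a unit simplex $\sigma$ of dimension $2\leq j\leq n$, this gives the first of the following facts.
\begin{itemize}
\item[(Q1)] A null-homotopic $\Lambda$-Lipschitz map $\partial\sigma\to X$ has a $C\Lambda$-Lipschitz extension to $\sigma$.
\item[(Q2)] Let $\alpha\in\pi_j(X)$, with $|\per\alpha|\leq\Lambda^j$ if $j$ is even. Then one can add $\alpha$ to a $\Lambda$-Lipschitz map $\sigma\to X$, keeping its boundary values, and obtain a $C\Lambda$-Lipschitz map.
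\end{itemize}
For (Q2), write $\alpha$ as a sum of $\lesssim\Lambda^j$ elements of a fixed finite set. Make the map constant on an inner ball, and insert representatives of these elements in disjoint cubes of side $\approx1/\Lambda$.

\subsection{Comparison with closed forms}

Assume that $\cE(g)$ and all the $\|c(g)\|_{(p/d_c)}$ are finite, and put
\[
\mathcal J=\cE(g)+\sum_{c\in\cP}\|c(g)\|_{(p/d_c)}^{p/d_c}.
\]
Let $c\in\cP$, $k=2d_c$ and $q=2p/k$. By the Hahn--Banach theorem, $c(g)$ is the trace of a closed form on $B$ of $L^q$-norm $\|c(g)\|_{(q)}$. Average its pullbacks by the diffeomorphisms $z\mapsto z+(1-|z|^2)a$, $|a|<1/8$, against a smooth weight. These maps fix $S$ pointwise. We obtain a smooth closed form $\Omega_c$ with trace $c(g)$, bounded at $z$ by a multiple of the average of the original form's norm on $B(z,\ell(z)/4)$. Therefore the numbers
\[
\Lambda_\sigma=1+\max_{c\in\cP}\,\sup_\sigma\,\ell\,|\Omega_c|^{1/(2d_c)}
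\]
(with $\Lambda_\sigma=1$ if $\cP=\emptyset$) satisfy
\begin{equation}\label{Lambda}
\sum_{\sigma\in RK}(\Lambda_\sigma-1)^{2p}\,\ell(\sigma)^{n-2p}\lesssim\mathcal J .
\end{equation}
Note that $\Lambda_\tau\leq\Lambda_\sigma$ if $\tau\subset\sigma$.

Put $\eta_c=\chi f_0^*c-\Omega_c$, and define a $(k-1)$-cochain on $RK$ by
\[
\beta_c(\tau)=\int_{\sh(\tau)}\eta_c .
\]
For a simplex of size $s$, Minkowski's inequality bounds the $L^q(dR)$-norm of $\beta_c(\tau)$ by a multiple of $s^{k-1}\int\|\eta_c(\rho\,\cdot)\|_{L^q(S)}d\rho$. The integral is over radii with $1-\rho\lesssim s$ and $\rho\gtrsim1$. There are $\lesssim s^{1-n}$ such simplices. Hardy's inequality, \eqref{chernbounds} and \eqref{latticeenergy} give
\begin{equation}\label{beta}
\E\sum_\tau|\beta_c(\tau)|^q\,\ell(\tau)^{n-2p}\lesssim\E\int_B|\eta_c|^q\lesssim\mathcal J .
\end{equation}

The form $\eta_c$ has zero trace, so its extension by zero has exterior derivative in $L^1(\mathbb R^n)$. By mollification, Stokes' theorem holds for it on $\sh(\pi_r\sigma)$, with no term on $S$, for each $k$-simplex $\sigma$ and almost every $(R,r)$. Since $k\leq m-1$, this shadow misses $Z$ for $r$ close to $1$, and then $d\eta_c=0$ near it. With suitable orientations of the shadows, for almost every $r$ close to $1$,
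\begin{equation}\label{cap}
\int_{\pi_r\sigma}(f_0^*c-\Omega_c)=\int_{\sh(\pi_r\partial\sigma)}\eta_c .
\end{equation}

\begin{lemma}\label{omit}
If $2p>m$, or if $\pi_{m-2}(G)$ is torsion-free, then $\cT(g)\lesssim\mathcal J$.
\end{lemma}

\begin{proof}
The shadow of a charged simplex meets $Z$. If $2p>m$, we apply Lemma \ref{shadow} with $j=m-1$ and \eqref{latticeenergy}.

Suppose that $\pi_{m-1}(X)\cong\pi_{m-2}(G)$ is torsion-free. If it is zero, no simplex is charged. Otherwise $m-1$ is even, and on the sphere of a charged simplex some $c\in\cP$ has a period of size $\gtrsim1$. Since $\Omega_c$ is closed, \eqref{cap} shows that this period is
\[
\pm\Big(\int_\sigma(f_0^*c-\Omega_c)-\beta_c(\partial\sigma)\Big).
\]
Raise this to the power $q$ and sum with the weights $\ell(\sigma)^{n-2p}$. We conclude by \eqref{fbounds}, \eqref{latticeenergy}, \eqref{Lambda} and \eqref{beta}.
\end{proof}

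\subsection{The extension}

\begin{proposition}\label{sufficiency}
If $g$ is unobstructed and $\cI(g)<\infty$, then $g$ is the trace of a singular bundle with $\int_B|F|^p\lesssim\cI(g)$, whose singular set has dimension at most $n-m-1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the region to be modified.} Mark an $n$-simplex of $RK$ if one of the following holds:
\begin{itemize}
\item it meets $Z$, or the shadow of one of its $(m-2)$-faces does;
\item it has a charged face;
\item it has a face $\tau$ with $|\beta_c(\tau)|>1$ for some $c\in\cP$.
\end{itemize}
Let $\mathcal S$ be the family of marked simplices. Each $B_v$ meets boundedly many simplices. So \eqref{latticeenergy}, Lemma \ref{shadow}, the definition of $\cT$ and \eqref{beta} give $\E\|\mathcal S\|\lesssim\cI(g)$. Fix a sample and a rotation for which $\|\mathcal S\|\lesssim\cI(g)$ and all the almost sure statements above hold. Among these we include unobstructedness for the radial projections of the countably many finite subcomplexes of $K^{(m-1)}$. Let $L$ be the subcomplex formed by the unmarked $n$-simplices and their faces.

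We will extend $f_0|_{L^{(m)}}$ to the $m$-skeleton of $RK$ with
\begin{equation}\label{control}
\operatorname{Lip}(f|_\sigma)\lesssim\Lambda_\sigma/\ell(\sigma)\quad\text{for every simplex }\sigma .
\end{equation}
On $L$ this bound holds by \eqref{fbounds}. By the Arzel\`a--Ascoli theorem it suffices to treat each finite subcomplex of the $m$-skeleton. Let $Y$ be the $(m-1)$-skeleton of such a subcomplex, and let $L'=L\cap Y$.

Call a Lipschitz map $f:Y\to X$ \emph{admissible} if it is null-homotopic, equals $f_0$ on $L'$, and for each $c\in\cP$ there is a real cochain $b_c$ on $Y$ with
\begin{equation}\label{admissible}
\int_\sigma(f^*c-\Omega_c)=b_c(\partial\sigma)\ \text{ for all $2d_c$-simplices }\sigma,\qquad|b_c|\leq1\text{ on }L' .
\end{equation}
By approximation, all maps and homotopies below can be taken Lipschitz. By Stokes' theorem, admissibility is preserved by homotopies relative to $L'$.

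\emph{Step 2: an admissible map exists.} Choose a generic $r$ so close to $1$ that $\sh(\pi_rY)$ misses $Z$ and \eqref{cap} holds on $Y$. Since $g$ is unobstructed, $f_0\circ\pi_r$ is null-homotopic on $Y$. On the $(m-2)$-skeleton of $L'$, the radial homotopy avoids $Z$ and gives a homotopy $H$ from $f_0$ to $f_0\circ\pi_r$. It extends over $L'$, because no simplex of $L'$ is charged. By the homotopy extension property, it extends to a homotopy on $Y$ from some map $f$ to $f_0\circ\pi_r$.

Apply Stokes' theorem to $H^*c$, and to $\Omega_c$ along the radial homotopy. Together with \eqref{cap}, this gives the identity in \eqref{admissible} with
\[
b_c(\tau)=\int_{\tau\times[0,1]}H^*c-\int_{\sh(\tau)\cap\{|z|<r\}}\Omega_c+\int_{\sh(\pi_r\tau)}\eta_c .
\]
If $\tau\in L'$, then $H$ is the radial homotopy on $\tau$, since $\dim\tau=2d_c-1\leq m-2$. So $b_c(\tau)=\beta_c(\tau)$, which has size at most $1$.

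\emph{Step 3: Lipschitz bounds.} We show by induction on $j\leq m-1$ that some admissible map satisfies \eqref{control} on the $j$-skeleton. For $j=1$, replace $f$ on the edges outside $L'$ by shortest geodesics. This is a homotopy, because $X$ is simply connected.

Let $j\geq2$, and let $f$ be admissible and satisfy \eqref{control} on the $(j-1)$-skeleton. For each $j$-simplex $\sigma\notin L'$, (Q1) gives an extension $f'$ of $f|_{\partial\sigma}$ satisfying \eqref{control}. Put $f'=f$ on $L'$. Let $\alpha\in C^j(Y,L';\pi_j(X))$ be the difference cochain of $f$ and $f'$.

If $j$ is odd, put $\zeta=0$. If $j=2d$, all the generators of degree $d$ belong to $\cP$, and we round $(b_c)_{d_c=d}$ to the lattice of periods, as in \cite{CDMW}. Since $|b_c|\leq1$ on $L'$, there is a relative cochain $\zeta\in C^{j-1}(Y,L';\pi_j(X))$ with $|\per\zeta-(b_c)_c|\lesssim1$ everywhere. The $c$-component of $\per\alpha(\sigma)$ is
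\[
\int_\sigma(f^*c-f'^*c)=b_c(\partial\sigma)+\int_\sigma\Omega_c-\int_\sigma f'^*c=b_c(\partial\sigma)+O(\Lambda_\sigma^j).
\]
Hence $|\per(\alpha-\delta\zeta)(\sigma)|\lesssim\Lambda_\sigma^j$.

In both cases use (Q2) to add $(\alpha-\delta\zeta)(\sigma)$ to $f'$ on each $\sigma\notin L'$. The resulting map on the $j$-skeleton satisfies \eqref{control}. Its difference cochain with $f$ is a relative coboundary, so by obstruction theory the two are homotopic on the $j$-skeleton, relative to $L'$. The homotopy extension property gives an admissible map on $Y$, which completes the induction.

The final map is null-homotopic on the boundary of each $m$-simplex. We extend it by $f_0$ on the $m$-simplices of $L$ and by (Q1) on the others. This proves \eqref{control}.

\emph{Step 4: higher skeleta.} If $m<n$, treat the simplices of dimension $j=m+1,\dots,n$ in turn. Use $f_0$ on those of $L$, and the $0$-homogeneous extension from the barycentre on the others. The resulting map $f$ is locally Lipschitz outside a locally finite union of simplices of dimension at most $n-m-1$. Since $2p<j$ at each stage, on every marked simplex
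\[
\int_\sigma|f^*\Theta|^p\lesssim\int_\sigma|df|^{2p}\lesssim\Lambda_\sigma^{2p}\,\ell(\sigma)^{n-2p}.
\]
For $m=n$ this is immediate from \eqref{control}. By \eqref{Lambda}, the marked simplices contribute $\lesssim\|\mathcal S\|+\mathcal J$.

On the other simplices $f=f_0$, and by \eqref{fbounds} their contribution is $\lesssim\sum\kappa_v^pt_v^{n-2p}$. By \eqref{latticeenergy} and Markov's inequality, the sample in Step 1 can be chosen so that this sum is also $\lesssim\cI(g)$. Lemma \ref{righttrace} shows that the trace is $g$.
\end{proof}

\section{Smooth data and the case of $U(1)$-bundles}\label{seccases}

\subsection{Smooth data}

\begin{proof}[Proof of Corollary \ref{corsmooth}]
Here the constants in $O(\cdot)$ depend on $a$. We have $\omega_{g_a}=O(D^2)$, so $\cE(g_a)<\infty$ and $\kappa_v=O(t_v^2)$. Thus $Z$ lies in a fixed compact subset of $B$, and $\cT(g_a)<\infty$.

Extend the bundle and $a$ radially to a collar of $S$. Let $s_v$ be the frame obtained by transporting the Borel frame at $\xi_v$ along arcs. On $B_v$ the connection form in this frame is $O(\ell)$. The transition functions satisfy $T'_{vw}=U_{vw}+O(\ell^2)$ and $dT'_{vw}=O(\ell)$. Let $u_v$ be the nearest point projection to $G$ of $\sum_w\lambda_wT'_{vw}T_{wv}$. This projection commutes with left and right multiplication by $G$. Hence $e_v\mapsto s_vu_v$ defines an isomorphism from $f_0^*V$ to the given bundle near $S$.

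We have $u_v=1+O(\ell^2)$ and $du_v=O(\ell)$. So the two connections differ by $O(\ell)$, and both have bounded curvature. Their transgression forms are then $O(\ell)$, which gives $c(g_a)=c(F_a)$.

If $m<n$, every map to $S$ from a complex of dimension $m-1$ is null-homotopic, and the $c(F_a)$ are exact because $0<2d_c<n-1$. If $m=n$, then $g_a$ is unobstructed exactly when the bundle is trivial, and in that case the $c(F_a)$ are exact. Now apply Theorem \ref{main}.
\end{proof}

We will use the following elementary bound. For $\Lambda>0$, summing over dyadic $t$,
\begin{equation}\label{elem}
\sum_tt^{1-2p}\min\{1,\Lambda t^2\}^s\leq C_{p,s}\,\Lambda^{p-1/2}\qquad\text{if }s>p-\tfrac12 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{corpure}]
There is always a generator of degree at most $2$, and there is one of degree $1$ exactly when $G$ is not semisimple. Also $\pi_0(G)=\pi_2(G)=0$. So the condition in the statement says that $\cP=\emptyset$ and $\pi_{m-2}(G)=0$.

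Suppose that it holds. Then $\cI=\cE$, and we must check that each $g$ with $\cE(g)<\infty$ is unobstructed. Since $m-2<n-1$, a Lipschitz map $\gamma:Y\to S$ extends over the cone on $Y^{(m-2)}$. The union of $Y$ and this cone has dimension at most $m-1$, so its generic image misses $Z$ near $S$. Thus $f_0\circ(rR\gamma)$ is null-homotopic on $Y^{(m-2)}$. It is then null-homotopic on $Y$, as $\pi_{m-1}(X)=0$.

Suppose next that there is some $c\in\cP$. Choose $\xi\in\mathfrak g$ with $c(\xi)\neq0$, and a smooth real $1$-form $\vartheta$ on $S$ with $(d\vartheta)^{d_c}\not\equiv0$. For $a=\Lambda\xi\vartheta$, Proposition \ref{necessity} gives $\cM(g_a)\geq C^{-1}\Lambda^p$. On the other hand $\omega_{g_a}\leq C\min\{1,\Lambda D^2\}$, so $\cE(g_a)\leq C\Lambda^{p-1/2}$ by \eqref{elem}. The estimate fails as $\Lambda\to\infty$.

Suppose finally that $\pi_{m-2}(G)\neq0$. Take a smooth connection on a nontrivial bundle over $S^{m-1}$, and pull it back by $x\mapsto x'/|x'|$, where $x=(x',x'')\in\mathbb R^m\times\mathbb R^{n-m}$. Almost every arc misses $\{x'=0\}$, and we get a datum with $\omega_g\leq C\min\{1,D^2/|x'|^2\}$. By \eqref{elem}, $\cE(g)\leq C\int_S|x'|^{1-2p}$. This is finite, because $m=n$ or $2p-1<m$. The isomorphism in the previous proof is local, so it exists near $RS^{m-1}$ for $R$ close to the identity. Hence $g$ is obstructed and $\cM(g)=\infty$.
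\end{proof}

\subsection{The case of $U(1)$-bundles}\label{abelian}

We use three known results.
\begin{itemize}
\item The elements of $\FZ$ which are smooth outside a finite set are $L^p$-dense in it \cite{KR}. Detailed proofs, with cubes as slicing sets, are in \cite{C,CG}.
\item The distance $d$ is unchanged if the term $\partial I$ is left out of its definition \cite[Section 2]{P1}.
\item If $u\in W^{1,1}(S^2,U(1))$, then $\frac1{2\pi i}d(u^{-1}du)$ is the boundary of an integer rectifiable current of finite mass, namely of a generic level set of $u$ \cite{ABO}.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{corU1}]
\emph{The two classes agree.} Write $F=2\pi i\Phi$. In the abelian case, \eqref{stokes} on the rectangles $[0,s]\times[0,1]$ is a scalar linear integral equation for $PQ$ as a function of $s$. Its solution gives
\begin{equation}\label{abstokes}
h_A(\partial\sigma)=\exp\Big(2\pi i\int_\sigma\Phi\Big).
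\end{equation}
Take squares which cover a sphere, or the boundary of a cube, and collapse $\partial[0,1]^2$ to a point. We find that the flux of $\Phi$ is an integer for almost every centre and radius. As a locally integrable function of the radius, the flux depends continuously on the centre. So the condition holds for every centre, and $\Phi\in\FZ$.

Conversely, an element of $2\pi i\FZ$ which is smooth outside a finite set is closed there, with periods in $2\pi i\mathbb Z$. It is therefore the curvature of a singular bundle. Density, Lemma \ref{gauge} and Proposition \ref{closure} show that every element of $2\pi i\FZ$ is the curvature of a weak connection. As $m=2$, the description of the traces follows from Corollary \ref{corpure}.

\emph{Measures are admissible.} Choose $o\in S^2$ which is not an atom of $\phi$, and put $g_\phi(x,y)=\exp(2\pi i\,\phi(\Delta_{oxy}))$, counting triangles with their orientation. This is a boundary datum. Since $\phi(S^2)\in\mathbb Z$, its product around almost every triangle $\Delta$ is $\exp(2\pi i\,\phi(\Delta))$. This gives the formula for $\cE(g_\phi)$. Moreover $\omega_{g_\phi}^p\lesssim\min\{1,|\phi|(\Delta)\}$, whose average over rotations is $\lesssim\min\{1,D^2|\phi|(S^2)\}$. Apply \eqref{elem} with $s=1$, which is allowed because $p<3/2$.

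\emph{The two boundary conditions agree.} Let $\phi\in L^p$. Two $U(1)$-valued data are equivalent exactly when their products around almost every triangle agree, as one sees by fixing a generic vertex. Put $\alpha_r=\int_r^1(\iota_{\partial_\rho}\Phi)_\rho\,d\rho$, where the subscript denotes pullback to $S^2$. Then $\|\alpha_r\|_{L^p}\to0$ as $r\to1$. By \eqref{abstokes}, for almost every $r$, the product of $g_1$ around almost every triangle $\Delta$ is
\[
\exp2\pi i\Big(\int_\Delta\Phi_r+\int_{\partial\Delta}\alpha_r\Big).
\]

Suppose that $d(\Phi_r,\phi)\to0$. Then $\phi-\Phi_r=d\alpha'_r+\sum n_i\delta_{a_i}$ with $\|\alpha'_r\|_{L^p}\to0$. By Stokes' theorem on almost every triangle, the displayed expression tends in measure to $\exp(2\pi i\int_\Delta\phi)$. So the trace is $g_\phi$.

Suppose conversely that the trace is $g_\phi$. Then $\int_\Delta(\phi-\Phi_r)\equiv\int_{\partial\Delta}\alpha_r$ modulo $\mathbb Z$. Solve $d\beta=\phi-\Phi_r-k\delta_o$ with $\beta\in L^1$, where $k=\int(\phi-\Phi_r)\in\mathbb Z$. The form $\beta-\alpha_r$ has integer circulation around almost every triangle. Hence there is a measurable $u$ with
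\[
\exp\Big(2\pi i\int_{\overline{xy}}(\beta-\alpha_r)\Big)=u(x)^{-1}u(y)\quad\text{for a.e. }(x,y).
\]
As in Lemma \ref{gauge}, $u\in W^{1,1}$ and $u^{-1}du=2\pi i(\beta-\alpha_r)$. Thus $\phi-\Phi_r=d\alpha_r+\partial I+k\delta_o$, and $d(\Phi_r,\phi)\leq\|\alpha_r\|_{L^p}\to0$.
\end{proof}

\section{Some questions}\label{secq}

Bilipschitz maps preserve test families, so Theorem \ref{main} transfers by pullback to every domain which is bilipschitz equivalent to the ball. On a general manifold a flat connection on the boundary need not have a flat extension, and a further term is needed.

\begin{question}
Which global term has to be added to $\cI$ on a compact manifold with boundary?
\end{question}

The term $\cT$ is defined through an auxiliary triangulation, even for smooth data. We have not studied it further in the cases left out by Lemma \ref{omit}.

\begin{question}
When $2p=m$ and $\pi_{m-2}(G)$ has torsion, can $\cT(g_a)$ be replaced by a classical expression in the connection $a$?
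\end{question}

The assumption $p>1$ enters through weak compactness and through Hardy's inequality.

\begin{question}
What are the traces of weak connections with $L^1$ curvature?
\end{question}

\end{document}
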